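\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
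\newtheorem{set}[thm]{Setting}
\numberwithin{equation}{section}

\begin{document}

\title[A global Bochner principle in class $\mathcal C$]{A global Bochner principle for Fujiki class $\mathcal C$ manifolds with vanishing first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be any compact complex manifold in Fujiki class $\mathcal C$ with vanishing first Chern class. We prove that $T_Y$ has a smooth Hermite--Einstein metric, so that holomorphic tensors are parallel on the whole of $Y$. We then determine all holomorphic geometric structures of affine type on a finite cover of $Y$. In particular they are locally homogeneous everywhere, as conjectured by Biswas, Dumitrescu and Guenancia. Using the K\"ahler minimal model program, we also extend their Bochner principle to all big classes, and show that $Y$ is covered by a torus if $c_2(Y)=0$. Outside class $\mathcal C$ local homogeneity fails: we construct a simply connected compact fivefold with trivial canonical bundle and a rigid holomorphic geometric structure of affine type which is nowhere locally homogeneous.
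\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a compact K\"ahler manifold with vanishing real first Chern class, Yau's theorem \cite{Ya} provides Ricci-flat K\"ahler metrics, and by the Bochner principle these metrics make every holomorphic tensor parallel \cite{Be}. Dumitrescu \cite{Du} deduced that holomorphic geometric structures of affine type on such a manifold are locally homogeneous, and that rigid ones exist only on finite quotients of tori. (The definitions are recalled in Section~\ref{sec:def}.)

A compact complex manifold belongs to Fujiki class $\mathcal C$ if it has a K\"ahler modification \cite{Va}. Biswas, Dumitrescu and Guenancia \cite{BDG} studied manifolds $Y$ in this class with $c_1(Y)=0$ which carry a nef and big $(1,1)$-class. They showed that holomorphic tensors are parallel for a Ricci-flat K\"ahler metric defined on a Zariski open set $\Om\subset Y$, and that structures of affine type are locally homogeneous on $\Om$. They made two conjectures: local homogeneity should hold on all of $Y$, and a manifold in class $\mathcal C$ with vanishing real Chern classes should be covered by a torus. The second one is restated in \cite{BD2} with only $c_1=c_2=0$ assumed.

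The closest later work is that of Biswas, Cao, Dumitrescu and Guenancia \cite{BCDG}. When $Y$ is Moishezon or $\dim Y\le4$, they drop the nef class and prove a decomposition theorem, a Bochner principle, and the uniformization by a torus in the presence of a rigid structure of affine type. They obtain local homogeneity outside an analytic subset of codimension at least two. (The introduction of \cite{BDG} attributes to \cite{BD} local homogeneity everywhere in the Moishezon case; the later paper \cite{BCDG} states only this weaker result.) They also prove the second conjecture when the algebraic dimension is at least $\dim Y-1$. Their decomposition theorem extends to all of class $\mathcal C$ as soon as suitable K\"ahler minimal models exist, and Hacon and Xie \cite{HX} have now established the K\"ahler minimal model program for big generalized klt pairs. Even with this extension, the statement of \cite{BCDG} on local homogeneity omits a subset of $Y$.

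Our first result needs no nef class and omits no point of $Y$ (see Theorem~\ref{thm:HE}).

\begin{bigthm}\label{thmA}
Let $Y$ be a compact connected complex manifold in Fujiki class $\mathcal C$ with $c_1(Y)=0$ in $H^2(Y,\R)$, and let $g$ be any hermitian metric on $Y$. Then $T_Y$ admits a smooth metric $h$ which is Hermite--Einstein with respect to $g$.

Every holomorphic tensor $\tau\in H^0(Y,T_Y^{\otimes p}\otimes {T_Y^*}^{\otimes q})$ is parallel on the whole of $Y$ for the Chern connection of $h$. In particular, a nonzero holomorphic tensor vanishes nowhere.
\end{bigthm}

The metric $h$ need not be K\"ahler, but we can still compute its complexified holonomy group. This leads to a Bochner principle for jets of all orders (see Theorem~\ref{thm:jets}), which gives the first conjecture in a stronger form.

\begin{bigthm}\label{thmB}
Let $Y$ be as in Theorem~\ref{thmA}.
\begin{enumerate}
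\item Around every point of $Y$ there are holomorphic coordinates in which all holomorphic geometric structures of affine type on $Y$ are translation invariant. Hence these structures are locally homogeneous on all of $Y$.
\item More precisely, a finite unramified cover $Y'$ of $Y$ has a splitting $T_{Y'}=\cO^{\oplus n_0}\oplus\cE_1\oplus\dots\oplus\cE_r$, and a holomorphic volume or symplectic form on each $\cE_i$, with the following property. A local biholomorphism of $Y'$ which preserves these $r$ forms and the $n_0$ one-forms given by the trivial summand preserves every holomorphic geometric structure of affine type on $Y'$.
\item If $Y$ carries a rigid holomorphic geometric structure of affine type, then $Y'$ is a complex torus and the lifted structure is translation invariant.
\end{enumerate}
\end{bigthm}

We do not know of a reference for (2) even in the K\"ahler case. Statement (3) can also be reached through \cite{BCDG} and \cite{HX}. Our proofs of Theorems~\ref{thmA} and~\ref{thmB} use no minimal model program. Their one recent ingredient is a positivity theorem from the preprint of Cao and P\u{a}un \cite{CP}, which builds on work of Ou \cite{Ou}.

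The next result does use the preprint \cite{HX}. It removes the nef hypothesis from \cite[Theorem~A]{BDG} in its original form, and settles the second conjecture (see Section~\ref{sec:mmp}).

\begin{bigthm}\label{thmC}
Let $Y$ be as in Theorem~\ref{thmA}.
\begin{enumerate}
\item In every big class $\alpha\in H^{1,1}(Y,\R)$, the singular Ricci-flat current is a K\"ahler metric on a non-empty Zariski open set, on which it makes all holomorphic tensors of $Y$ parallel.
\item If $c_2(Y)=0$ in $H^4(Y,\R)$, then $Y$ has a finite unramified cover which is a complex torus.
\end{enumerate}
\end{bigthm}

Part (1) is a short deduction from \cite{HX} and the singular Bochner principle of \cite{CGGN}. Part (2) follows the strategy of \cite{BCDG}, which passes through the stability of the summands of $T_Y$.

It remains to ask whether class $\mathcal C$ is needed. Biswas and Dumitrescu \cite[Question~1.1]{BD} asked if structures of affine type are locally homogeneous on every compact complex manifold with trivial canonical bundle. It is shown in \cite{BCDG} that a simply connected such manifold with a rigid structure of affine type must be a non-isotrivial family of tori over a Moishezon base. It is also shown there that this cannot happen in dimension three, and conjectured that it never happens. We answer the question negatively and disprove this conjecture (see Section~\ref{sec:ex}).

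\begin{bigthm}\label{thmD}
There is a simply connected compact complex manifold $M$ of dimension five with trivial canonical bundle which carries
\begin{enumerate}
\item a nonzero holomorphic two-form vanishing on a divisor, and
\item a rigid holomorphic geometric structure of affine type which is not locally homogeneous on any non-empty open set.
\end{enumerate}
\end{bigthm}

We do not know whether Theorem~\ref{thmA} holds for all compact $\ddb$-manifolds with trivial canonical bundle.

\section{Hermite--Einstein metrics and Bochner principle}\label{sec:HE}

\subsection{Degrees and pseudoeffective classes}

For elliptic curves Theorems~\ref{thmA}--\ref{thmC} are elementary, so we work in the following situation.

\begin{set}\label{set}
$Y$ is a compact connected complex manifold of dimension $n\ge2$ in class $\mathcal C$, with $c_1(Y)=0$ in $H^2(Y,\R)$, and $f:X\to Y$ is a K\"ahler modification.
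\end{set}

These assumptions pass to connected finite unramified covers. We have $\pi_1(X)=\pi_1(Y)$, and $K_X=f^*K_Y+E$ for an effective divisor $E$ whose support is the exceptional locus of $f$. In particular $K_X$ is pseudoeffective. The $\ddb$-lemma holds on $Y$. So holomorphic forms on $Y$ are closed, and line bundles with vanishing real first Chern class are unitary flat.

Every hermitian metric on $Y$ is conformal to a Gauduchon metric, that is, to one with $\ddb\om^{n-1}=0$. The degree of a torsion-free sheaf $\cF$ is then $\int_Yc_1(\cF)\wedge\om^{n-1}$, and stability is defined as usual \cite{LT}. A nonzero pseudoeffective class has positive degree. A nonzero homomorphism between stable bundles of degree zero is an isomorphism.

\begin{thm}[{Cao--P\u{a}un \cite[Theorem~1.4]{CP}}]\label{thm:CP}
Let $X$ be a compact K\"ahler manifold with $K_X$ pseudoeffective. If $\mathcal Q$ is a torsion-free quotient of $(\Om^1_X)^{\otimes m}$, $m\ge1$, then $\det\mathcal Q$ is pseudoeffective.
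\end{thm}

\subsection{Splitting of the tangent bundle}

The idea of splitting off a subsheaf by complex conjugation and duality goes back to Bogomolov \cite{Bo}; see also \cite{LPT}.

\begin{lemm}\label{lem:dual}
In Setting~\ref{set}, let $L$ be a line bundle with $c_1(L)=0$, and let $0\ne\xi\in H^0(Y,\Lambda^pT_Y\otimes L^{-1})$. Then there is $w\in H^0(Y,\Om^p_Y\otimes L)$ with $\langle w,\xi\rangle=1$.
\end{lemm}

\begin{proof}
For a unitary flat line bundle $L'$, conjugation gives an antilinear isomorphism
\[
H^0(Y,\Om_Y^q\otimes L')\longrightarrow H^q(Y,L'^{-1}).
\]
Indeed, on $X$ this is Hodge theory with unitary coefficients. Pull-back by $f$ is an isomorphism on the left side by Hartogs' theorem, and on the right side because $Rf_*\cO_X=\cO_Y$.

View $\xi$ as a section $v$ of $\Om_Y^{n-p}\otimes K_Y^{-1}\otimes L^{-1}$. Then $[\bar v]\ne0$ in $H^{n-p}(Y,K_Y\otimes L)$. The Serre dual of this space is $H^p(Y,L^{-1})$, whose elements are the classes $[\bar w]$ with $w\in H^0(Y,\Om^p_Y\otimes L)$. So $w\wedge v\not\equiv0$ for some $w$. But $w\wedge v=\pm\langle w,\xi\rangle$ is a holomorphic function on $Y$, hence a nonzero constant.
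\end{proof}

\begin{prop}\label{prop:split}
In Setting~\ref{set}, let $\cF\subset T_Y$ be a nonzero saturated subsheaf. Then $-c_1(\cF)$ is pseudoeffective. If $c_1(\cF)=0$, then $\cF$ is a direct summand of $T_Y$.
\end{prop}

\begin{proof}
Let $\cF_X\subset T_X$ be the saturated subsheaf which agrees with $\cF$ where $f$ is an isomorphism. The map $\Om^1_X\to\cF_X^*$ is onto in codimension one, so $-c_1(\cF_X)$ is pseudoeffective by Theorem~\ref{thm:CP}. Its direct image is $-c_1(\cF)$, which is therefore pseudoeffective.

Suppose that $c_1(\cF)=0$. Let $p$ be the rank of $\cF$, let $L=\det\cF$, and let $\xi$ be the section given by $L\to\Lambda^pT_Y$. Take $w$ as in Lemma~\ref{lem:dual}, and define a holomorphic endomorphism $\Pi$ of $T_Y$ by
\[
\lambda(\Pi u)=\langle\lambda\wedge\iota_uw,\xi\rangle\qquad(u\in T_Y,\ \lambda\in\Om^1_Y).
\]
Where $\cF$ is a subbundle, choose a local frame $e_1,\dots,e_p$ of it and trivialize $L$ accordingly. Then $w(e_1,\dots,e_p)=1$ and
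\[
\Pi u=\sum_j w(e_1,\dots,e_{j-1},u,e_{j+1},\dots,e_p)\,e_j .
\]
So $\Pi$ is a projection onto $\cF$ on a dense open set, and $\Pi^2=\Pi$ everywhere. The image of $\Pi$ is a direct summand, and it equals $\cF$ since both are saturated.
\end{proof}

\subsection{Parallelism of tensors}

\begin{thm}\label{thm:HE}
In Setting~\ref{set}, $T_Y$ is polystable of degree zero for every Gauduchon metric. For every hermitian metric $g$ on $Y$ there is a smooth metric $h$ on $T_Y$ whose curvature satisfies $\Lambda_g\Theta_h=0$. All holomorphic tensors on $Y$ are parallel for the Chern connection of $h$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:split}, a saturated subsheaf of $T_Y$ has degree at most zero. If its degree is zero, then its first Chern class vanishes and it is a direct summand. By induction on the rank, $T_Y$ is a direct sum of stable bundles of degree zero.

The equation $\Lambda_g\Theta_h=0$ depends only on the conformal class of $g$, so we may take $g$ Gauduchon. The theorem of Li and Yau \cite{LY,LT}, that polystable bundles on a compact Gauduchon manifold have Hermite--Einstein metrics, provides $h$.

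The induced metrics on tensor bundles satisfy the same equation. If $\tau$ is a holomorphic section of a hermitian bundle with $\Lambda_g\Theta=0$ and Chern connection $D$, then $\Lambda_g(\sqrt{-1}\,\ddb|\tau|^2)=|D\tau|^2$. By the maximum principle $|\tau|$ is constant, and so $D\tau=0$.
\end{proof}

This proves Theorem~\ref{thmA}.

\subsection{The holonomy group}

Fix $g$ and $h$ as above, with $g$ Gauduchon, and let $V$ be the tangent space at a base point. Let $G\subset\mathrm{GL}(V)$ be the Zariski closure of the holonomy group of the Chern connection of $h$; compare \cite{BK}. It is reductive, because the holonomy is unitary.

The $G$-orbits of the frames obtained by parallel transport form a principal $G$-subbundle $P$ of the frame bundle. It is a holomorphic subbundle, since the horizontal spaces of a Chern connection are complex. For a rational $G$-module $W$, write $W_P$ for the associated vector bundle; thus $V_P=T_Y$. A holonomy-invariant hermitian product on $W$ gives a metric on $W_P$ with $\Lambda_g\Theta=0$. As in the last proof, its holomorphic sections are parallel:
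\begin{equation}\label{eq:inv}
H^0(Y,W_P)=W^G .
\end{equation}
Hermite--Einstein bundles are polystable \cite{LT}. If $W$ is irreducible, then $W_P$ is also simple by \eqref{eq:inv}, so it is stable of degree zero.

Since $h$ need not be K\"ahler, Berger's classification is not available. We use the following three results instead. The first prolongation $\fg^{(1)}$ of a Lie algebra $\fg\subset\mathfrak{gl}(V)$ is the space of symmetric bilinear maps $A:V\times V\to V$ with $A(u,\cdot)\in\fg$ for all $u$.
\begin{enumerate}
\item[(a)] (Wang \cite{Wa}.) On a compact K\"ahler manifold $X$, the set of line bundles $L$ with vanishing real first Chern class and $H^0(X,\Om^p_X\otimes L)\ne0$ is a finite union of torsion translates of subtori.
\item[(b)] (Cartan, Kobayashi--Nagano \cite{KN}.) An irreducible complex Lie subalgebra of $\mathfrak{sl}(V)$ with nonzero first prolongation is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.
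\item[(c)] (Campana \cite[Theorems 5.1 and 7.8]{Ca}; see also \cite{CCE}.) If $X$ is compact K\"ahler of Kodaira dimension zero, then every finite-dimensional complex representation of $\pi_1(X)$ has virtually abelian image.
\end{enumerate}

\begin{thm}\label{thm:hol}
In Setting~\ref{set}, after replacing $Y$ by a finite unramified cover, we have
\[
V=V_0\oplus V_1\oplus\dots\oplus V_r,\qquad G=G_1\times\dots\times G_r .
\]
Here $\dim V_i\ge2$ for $i\ge1$, and $G_i$ is $\mathrm{SL}(V_i)$ or $\mathrm{Sp}(V_i)$, acting trivially on the other summands. None of the bundles $\cE_i=(V_i)_P$, $i\ge1$, admits a holomorphic connection.
\end{thm}

\begin{proof}
On covers we use the pulled-back metrics. Passing to the cover defined by $\pi_1(Y)\to G/G^0$, we may assume that $G$ is connected. Further finite covers then leave $G$ unchanged. Write $V=\bigoplus_aV_a$ as a sum of irreducible modules, and put $\cE_a=(V_a)_P$.

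\smallskip\noindent
\emph{Step 1: $G$ is semisimple.} Let $p=\dim V_a$. By Proposition~\ref{prop:split}, the degree zero line bundle $L=\det\cE_a$ has $c_1(L)=0$, and clearly $H^0(Y,\Om_Y^p\otimes L)\ne0$. Only finitely many line bundles have these two properties, because the inverse of any of them is isomorphic to a stable summand of the polystable bundle $\Om^p_Y$. The corresponding sets of line bundles on $Y$ and $X$ are identified by $f^*$, so $L$ is torsion by (a).

By \eqref{eq:inv}, the character $\det V_a$ of $G$ has finite order. It is thus trivial. By Schur's lemma the centre of $G$ is finite. Moreover $K_Y$ is trivial, so $X$ has Kodaira dimension zero.

\smallskip\noindent
\emph{Step 2: the summands without holomorphic connection.} Choose local holomorphic connections $\nabla_j$ on $P$. The cocycle $\nabla_j-\nabla_k$ represents the Atiyah class of $P$ in $H^1(Y,(V^*\otimes\fg)_P)$. Antisymmetrization $V^*\otimes\fg\to\Lambda^2V^*\otimes V$ has kernel $\fg^{(1)}$, and sends this cocycle to the coboundary of the torsions of the $\nabla_j$. (This symmetry of the Atiyah class is well known \cite{Ka}.) Since $G$-modules are completely reducible, the Atiyah class lies in the summand $H^1(Y,\fg^{(1)}_P)$.

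For $A\in\fg^{(1)}$ and $a\ne b$, symmetry gives $A(V_a,V_b)\subset V_a\cap V_b=0$. Suppose that $\cE_a$ has no holomorphic connection. Its Atiyah class, which is induced by that of $P$, is then nonzero. So some $A\in\fg^{(1)}$ is nonzero on $V_a\times V_a$. By (b), the image $\fg_a$ of $\fg$ in $\mathfrak{sl}(V_a)$ is $\mathfrak{sl}(V_a)$ or $\mathfrak{sp}(V_a)$, and is therefore simple. The elements of $\fg$ which kill every $V_b$ with $b\ne a$ form an ideal of $\fg_a$. It contains $A(u,\cdot)$ for all $u\in V_a$, so it is all of $\fg_a$.

Call these summands $V_1,\dots,V_r$, and let $V_0$ be the sum of the others. We have shown that $G=G_0\times G_1\times\dots\times G_r$, with $G_1,\dots,G_r$ as in the statement and $G_0\subset\mathrm{GL}(V_0)$ connected and semisimple. It remains to prove that $G_0$ is trivial.

\smallskip\noindent
\emph{Step 3: $\cE_0=(V_0)_P$ is a summand of a flat bundle.} The bundle $\cE_0$ has a holomorphic connection. As $\fg_0$ is a direct summand of the $G_0$-module $\mathfrak{gl}(V_0)$, so does the principal $G_0$-bundle $P_0=P/(G_1\times\dots\times G_r)$. Let $\varpi$ be its connection form, and let $\theta$ be the $V_0$-valued form on $P_0$ given by the projection $T_Y\to\cE_0$. The forms $d\varpi+\frac12[\varpi,\varpi]$ and $d\theta+\varpi\wedge\theta$ are holomorphic sections of associated bundles. By \eqref{eq:inv} they are given by constant tensors
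\[
R\in(\Lambda^2V^*\otimes\fg_0)^G,\qquad S\in(\Lambda^2V^*\otimes V_0)^G .
\]
The invariants of $G_1\times\dots\times G_r$ in $\Lambda^2V^*$ form a sum $\Lambda^2V_0^*\oplus I$, where $G$ acts trivially on $I$. The $I$-component of $R$ lies in $I\otimes\fg_0^{G_0}=0$. The $I$-component of $S$ lies in $I\otimes V_0^{G_0}$. For $\lambda\in(V_0^*)^{G_0}$, the form $\lambda\circ\theta$ comes from a holomorphic one-form on $Y$, so $\lambda\circ S=d(\lambda\circ\theta)=0$. Hence this component vanishes too, and $R,S$ are two-forms on $V_0$.

On $\fl=\fg_0\oplus V_0$, extend the bracket of $\fg_0$ to a skew-symmetric one by
\[
[\xi,u]=\xi u,\qquad [u,v]=-R(u,v)-S(u,v)\qquad(\xi\in\fg_0,\ u,v\in V_0).
\]
It is $G_0$-equivariant, and $\kappa=\varpi+\theta$ satisfies $d\kappa+\frac12[\kappa,\kappa]=0$. Differentiating gives $[[\kappa,\kappa],\kappa]=0$. This is the Jacobi identity, because $\kappa$ maps each tangent space onto $\fl$. So $s\mapsto ds+[\kappa,s]$, acting on equivariant maps $s:P_0\to\fl$, is a flat holomorphic connection on $\fl_P=(\fg_0)_P\oplus\cE_0$.

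\smallskip\noindent
\emph{Step 4: conclusion.} By (c), the monodromy of $\fl_P$ becomes abelian on a finite unramified cover. There $\fl_P$ is filtered by flat line bundles, which have degree zero. Each $\cE_a\subset\cE_0$ remains stable on that cover, and maps nontrivially to one of these line bundles. So it has rank one, and the connected semisimple group $G$ acts trivially on $V_a$. Thus $G_0$ is trivial.
\end{proof}

\section{Geometric structures in class $\mathcal C$}

\subsection{Structures of affine type}\label{sec:def}

We follow \cite{Gr,DG}. Let $R^k(Y)$ be the bundle of $k$-jets at $0$ of local biholomorphisms from $V\simeq\C^n$ to $Y$. It is principal under the algebraic group $D^k$ of $k$-jets of biholomorphisms of $(V,0)$.

\begin{defi}
A \emph{holomorphic geometric structure of affine type} and order $k$ is a $D^k$-equivariant holomorphic map $\phi:R^k(Y)\to Z$, where $Z$ is an affine variety with an algebraic $D^k$-action.
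\end{defi}

The structure is \emph{locally homogeneous} on an open set if, at each of its points, the local vector fields whose flows preserve $\phi$ span the tangent space. It is \emph{rigid} if for some $l\ge k$ the following holds at every point $y$: an $(l+1)$-jet of biholomorphism which fixes $y$ and preserves the $(l+1-k)$-jet of $\phi$ at $y$ is determined by its $l$-jet. Tensors and affine connections are of affine type. Affine connections and holomorphic Riemannian metrics are rigid.

\subsection{Adapted coordinates}

In this subsection and the next, we assume that the conclusion of Theorem~\ref{thm:hol} holds on $Y$ itself. Choose a basis $\lambda_1,\dots,\lambda_{n_0}$ of $V_0^*$, and a volume or symplectic form $\eta_i$ on $V_i$ with stabilizer $G_i$. We call these the \emph{basic forms}. We regard them both as constant forms on $V$ and, by \eqref{eq:inv}, as holomorphic forms on $Y$.

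\begin{lemm}\label{lem:chart}
Every point of $Y$ has a chart with values in $V$ which identifies the basic forms on $Y$ with those on $V$.
\end{lemm}

\begin{proof}
The basic forms on $Y$ are closed. Local primitives of the $\lambda_j$ give a submersion $z_0$ to $V_0$. The kernel of $\eta_i$ is the subbundle $\bigoplus_{j\ne i}\cE_j$. As $\eta_i$ is closed, this subbundle is integrable, and $\eta_i$ descends to a volume or symplectic form on the local leaf space. By Darboux's theorem, or its elementary analogue for volume forms, $\eta_i$ is the pull-back of the constant form by a local submersion $z_i$ to $V_i$. Then $(z_0,\dots,z_r)$ is the required chart.
\end{proof}

A local biholomorphism of $V$ which preserves the basic forms preserves their kernels. So it is locally of the form $(z_0+c,\psi_1(z_1),\dots,\psi_r(z_r))$, with $\psi_i^*\eta_i=\eta_i$. Let $G^k\subset D^k$ be the group of $k$-jets of such maps fixing $0$. The $k$-jets of germs $(V,0)\to Y$ which respect the basic forms make up a holomorphic principal $G^k$-subbundle $P^k\subset R^k(Y)$. We have $G^1=G$ and $P^1=P$.

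Let $\fs_{i,d}$ be the space of homogeneous polynomial vector fields of degree $d$ on $V_i$ which preserve $\eta_i$. It is an irreducible $G_i$-module. In the symplectic case it is $S^{d+1}V_i^*$, and in the volume case it is the kernel of the contraction $S^dV_i^*\otimes V_i\to S^{d-1}V_i^*$. If a germ tangent to the identity preserves the basic forms, so does its lowest nonlinear term, viewed as a vector field. That term can be removed by composing with its flow. Hence
\[
G^k=G\ltimes N,\qquad N=\exp\fn,\qquad \fn=\bigoplus_{i=1}^r\bigoplus_{d=2}^k\fs_{i,d},
\]
with $N$ unipotent. Choose linear coordinates on $V_i$ in which $\eta_i$ is the standard volume form or $dx_1\wedge dx_2+dx_3\wedge dx_4+\cdots$. Then $x_2^2\partial_1\in\fs_{i,2}$ and $x_1^d\partial_2\in\fs_{i,d}$ do not commute. By irreducibility $[\fs_{i,2},\fs_{i,d}]=\fs_{i,d+1}$, so
\begin{equation}\label{eq:ab}
\fn/[\fn,\fn]=\fs_{1,2}\oplus\dots\oplus\fs_{r,2}\qquad(k\ge2).
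\end{equation}
The summands are irreducible and pairwise non-isomorphic as $G$-modules.

\subsection{A Bochner principle of higher order}

\begin{thm}\label{thm:jets}
Every $G^k$-equivariant holomorphic map $s$ from $P^k$ to a rational $G^k$-module $W$ is constant.
\end{thm}

\begin{proof}
We may assume that $W\ne0$ is spanned by the values of $s$. The group $N$ acts trivially on $W/\fn W\ne0$, so the induced map to $W/\fn W$ descends to $P=P^k/N$. By \eqref{eq:inv} it is constant, with $G$-invariant value. Thus $W/\fn W$ is the trivial module $\C$, and we may assume that this value is $1$. It suffices to show that $\fn W=0$.

Suppose not. Dividing $W$ by a maximal proper submodule of $\fn W$, we may assume that $W_1=\fn W$ is irreducible. Then $\fn W_1=0$. Let $w_0\in W$ be a $G$-invariant lift of $1$. The map
\[
c:\fn\longrightarrow W_1,\qquad \xi\longmapsto\xi w_0,
\]
is $G$-equivariant and surjective, and it vanishes on $[\fn,\fn]$. By \eqref{eq:ab}, it is an isomorphism on one $\fs_{i,2}$ and vanishes on the others. Since $\exp(\xi)w_0=w_0+c(\xi)$, the group $G^k$ is transitive on $w_0+W_1$. The stabilizer $H$ of $w_0$ consists of the jets whose component $\psi_i$ has no quadratic term. As $s$ takes its values in $w_0+W_1$, the set $Q=s^{-1}(w_0)$ is a holomorphic principal $H$-subbundle of $P^k$.

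Let $u:(V,0)\to(Y,y)$ be a germ which respects the basic forms. Its differential trivializes $\cE_i$ near $y$, and so defines a connection on $\cE_i$ there. The value of this connection at $y$ depends only on the $2$-jet of $u$. Replacing $u$ by $u\circ\psi$ changes the trivialization by $d\psi_i$, whose first derivatives vanish at $0$ when the jet of $\psi$ lies in $H$. So all points of $Q$ above $y$ give the same value, and $Q$ defines a holomorphic connection on $\cE_i$. This contradicts Theorem~\ref{thm:hol}.
\end{proof}

\subsection{Local homogeneity and rigidity}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $Y'$ be the cover given by Theorem~\ref{thm:hol}, and let $\phi:R^k(Y')\to Z$ be a structure of affine type. Embed $Z$ equivariantly in a rational $D^k$-module. By Theorem~\ref{thm:jets}, $\phi$ is constant on $P^k$. A local biholomorphism which preserves the basic forms maps $P^k$ to itself. Since $R^k(Y')=P^k\cdot D^k$, it preserves $\phi$. This proves (2).

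Translations in the charts of Lemma~\ref{lem:chart} preserve the basic forms. These charts descend locally to $Y$, which proves (1).

If $r\ge1$, consider in such a chart the maps $x_2\mapsto x_2+x_1^{l+1}$ of $V_1$, all other coordinates being fixed. They preserve the basic forms, hence $\phi$. Each has the same $l$-jet at $0$ as the identity but a different $(l+1)$-jet, so $\phi$ is not rigid. Thus a rigid structure forces $r=0$. The closed forms $\lambda_j$ then trivialize $\Om^1_{Y'}$, and the dual vector fields commute. So $Y'$ is a torus, and $\phi$ is translation invariant by (2).
\end{proof}

Conversely, every $G^k$-fixed point of $Z$ defines a structure which is constant on $P^k$. So the structures on $Y'$ with values in $Z$ correspond bijectively to the points of $Z^{G^k}$.

\begin{coro}
A compact connected manifold in class $\mathcal C$ with a holomorphic affine connection or a holomorphic Riemannian metric is finitely covered by a torus, on which the structure is translation invariant.
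\end{coro}

\begin{proof}
In both cases $c_1=0$, by \cite{At} and the Hodge decomposition in the first case and because $T_Y\simeq T_Y^*$ in the second. Apply Theorem~\ref{thmB}(3).
\end{proof}

\section{Big classes and the second Chern class}\label{sec:mmp}

We return to Setting~\ref{set}. By Theorem~\ref{thm:hol}, $K_Y$ is trivial on a finite unramified cover, so it is torsion.

\subsection{The K\"ahler model of a big class}

We use the following case of the existence of good log terminal models, where the model has been composed with its contraction.

\begin{thm}[{Hacon--Xie \cite[Theorem~1.1(2)]{HX}}]\label{thm:HX}
Let $X$ be a compact K\"ahler manifold and $\beta$ a K\"ahler class. Let $B$ be an effective $\R$-divisor with simple normal crossing support and coefficients less than $1$, such that $\zeta=c_1(K_X)+[B]+\beta$ is big.

Then there are a normal compact K\"ahler space $Z$, a K\"ahler class $\alpha_Z$, and a bimeromorphic map $X\dashrightarrow Z$ whose inverse contracts no divisor, with the following property. On a common K\"ahler resolution $p:\widehat X\to X$, $\nu:\widehat X\to Z$, we have $p^*\zeta=\nu^*\alpha_Z+[F_0]$ with $F_0$ effective and $\nu$-exceptional.
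\end{thm}

We also need a standard fact.

\begin{lemm}\label{lem:exc}
Let $\mu:\widehat X\to Z$ be a resolution of a normal compact space, $\theta$ a smooth real $(1,1)$-form with local potentials on $Z$, and $F$ an effective $\mu$-exceptional $\R$-divisor. Every closed positive current in the class $\mu^*[\theta]+[F]$ equals $\mu^*(\theta+dd^cu)+[F]$ for some $\theta$-psh function $u$.
\end{lemm}

\begin{proof}
Write the current as $\mu^*\theta+[F]+dd^cu$ with $u\in L^1$. Off the exceptional locus, $u$ descends to a $\theta$-psh function on the complement of a subset of codimension at least two in $Z$. This function extends to $Z$ by normality.
\end{proof}

\begin{prop}\label{prop:model}
Let $\alpha$ be a big class on $Y$. There are a compact K\"ahler space $Z$ with canonical singularities and torsion canonical sheaf, a K\"ahler class $\alpha_Z$, a compact K\"ahler manifold $\widehat X$, and modifications $\rho:\widehat X\to Y$, $\nu:\widehat X\to Z$ such that
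\begin{enumerate}
\item every $\rho$-exceptional divisor is $\nu$-exceptional, and
\item $\rho^*\alpha=\nu^*\alpha_Z+[F]$ with $F$ effective and $\nu$-exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
By regularization of K\"ahler currents and resolution of singularities \cite{DP}, we may choose $f:X\to Y$ so that $f^*\alpha=\beta+[B]$, with $\beta$ K\"ahler and $B$ effective with simple normal crossing support. Rescaling $\alpha$, we make the coefficients of $B$ less than $1$. Apply Theorem~\ref{thm:HX} to $\zeta=f^*\alpha+[E]$, and put $\rho=f\circ p$. Then
\[
\rho^*\alpha+[p^*E]=\nu^*\alpha_Z+[F_0].
\]
Let $\om_0\in\alpha_Z$ be a smooth K\"ahler form. Lemma~\ref{lem:exc}, applied to $\rho$ and the current $\nu^*\om_0+[F_0]$, shows that $F=F_0-p^*E$ is effective. This gives (2). A $\rho$-exceptional divisor is either $p$-exceptional or a component of $p^*E\le F_0$, which gives (1).

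By (1), a nowhere vanishing pluricanonical form on $Y$ induces one on $Z$ outside codimension two. It is holomorphic on $\widehat X$. So $K_Z$ is torsion and $Z$ has canonical singularities.
\end{proof}

The statement persists if $\widehat X$ is replaced by a higher K\"ahler model. Remove from $\widehat X$ the exceptional loci of $\rho$ and $\nu$, and let $\Om$ be the resulting open set. It is identified with a Zariski open subset of both $Y$ and $Z$. By (1), its complement in $Z$ has codimension at least two.

\subsection{Singular Ricci-flat metrics}

A trivialization of a power of $K_Y$ defines a canonical probability measure on $Y$. The singular Ricci-flat current of a big class $\alpha$ is the unique closed positive current in $\alpha$ whose non-pluripolar Monge--Amp\`ere measure is $\mathrm{vol}(\alpha)$ times this measure \cite{BEGZ,BDG}.

\begin{proof}[Proof of Theorem~\ref{thmC}(1)]
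Apply Proposition~\ref{prop:model}. The class $\alpha_Z$ contains a positive current $\om_Z$ with bounded potentials which is a Ricci-flat K\"ahler metric on $Z_{\rm reg}$ \cite{EGZ,Pa}. By \cite[Theorem~A]{CGGN}, every holomorphic tensor on $Z_{\rm reg}$ is parallel for $\om_Z$.

By Lemma~\ref{lem:exc}, the current $\nu^*\om_Z+[F]$ has minimal singularities in $\rho^*\alpha$, and so has full mass. Its non-pluripolar Monge--Amp\`ere measure is that of $\om_Z$, a multiple of the canonical measure. Hence its direct image on $Y$ is the singular Ricci-flat current of $\alpha$, and this current equals $\om_Z$ on $\Om$. A holomorphic tensor on $Y$ extends from $\Om$ to $Z_{\rm reg}$ by Hartogs' theorem, so it is parallel on $\Om$.
\end{proof}

\subsection{Vanishing of the second Chern class}

\begin{proof}[Proof of Theorem~\ref{thmC}(2)]
We may assume that the conclusion of Theorem~\ref{thm:hol} holds on $Y$. As in the proof of Theorem~\ref{thmB}(3), it suffices to show that $r=0$.

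Let $\om_X$ be a K\"ahler form on $X$. Apply Proposition~\ref{prop:model} to the big class $\alpha=[f_*\om_X]$, with $\rho$ factoring as $f\circ p$. The classes $a=p^*[\om_X]$ and $b=\nu^*\alpha_Z$ are nef, and $b^{n-1}\cdot D=0$ for every $\rho$-exceptional divisor $D$. For $\gamma\in H^{1,1}(Y,\R)$ put $\ell(\gamma)=\rho^*\gamma\cdot b^{n-1}$.

We claim that $\ell(\gamma)>0$ if $\gamma$ is pseudoeffective and nonzero. We have $\rho^*f_*\om_X=p^*\om_X+[F_1]$ with $F_1$ effective and $\rho$-exceptional. Lemma~\ref{lem:exc}, applied to $\nu$, gives $F_1\ge F$. Thus $b-a=[F_1-F]$ is the class of an effective $\rho$-exceptional divisor. If $\widehat D$ is the strict transform of a prime divisor $D\subset Y$, it follows that
\[
\ell([D])=\widehat D\cdot b^{n-1}=\widehat D\cdot a^{n-1}+\sum_{j=0}^{n-2}\widehat D\cdot(F_1-F)\cdot a^jb^{n-2-j}>0 .
\]
Now let $T\in\gamma$ be a positive current. The class $b$ contains a smooth semipositive form which is positive on $\Om$. So $\ell(\gamma)\ge0$, and equality forces $T$ to vanish on $\Om$. In that case $T$ is an effective $\R$-divisor by the support theorem, and the last inequality gives $T=0$. This proves the claim. Since the pseudoeffective cone is closed, there is $\delta>0$ such that $\ell\ge\delta$ on its nonzero integral classes.

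Next we show that each $\rho^*\cE_i$ is stable for K\"ahler classes close to $b$; this is the usual openness argument, see \cite{Cao}. Let $0\ne\widehat\cF\subsetneq\rho^*\cE_i$ be saturated, and let $\cF\subset\cE_i$ be the corresponding saturated subsheaf on $Y$. The class $-c_1(\cF)$ is pseudoeffective by Proposition~\ref{prop:split}, and nonzero because $\cE_i$ is stable. As $c_1(\widehat\cF)-\rho^*c_1(\cF)$ is the class of a $\rho$-exceptional divisor, we get $c_1(\widehat\cF)\cdot b^{n-1}\le-\delta$.

Fix a K\"ahler class $\kappa$ on $\widehat X$. Since curvature decreases in subsheaves, $C\kappa-c_1(\widehat\cF)$ is pseudoeffective for a constant $C$ independent of $\widehat\cF$. Therefore, for $0<\ep\le1$,
\[
c_1(\widehat\cF)\cdot(b+\ep\kappa)^{n-1}\le-\delta+C'\ep ,
\]
with $C'$ independent of $\widehat\cF$. So all the $\rho^*\cE_i$ are stable for $b+\ep\kappa$ when $\ep$ is small.

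By the Uhlenbeck--Yau theorem and the Kobayashi--L\"ubke inequality \cite{UY,LT}, we have $c_2(\rho^*\cE_i)\cdot(b+\ep\kappa)^{n-2}\ge0$, with equality only if $\rho^*\cE_i$ is unitary flat. Since $c_1(\cE_i)=0$, the classes $c_2(\cE_i)$ add up to $c_2(Y)=0$. So every $\rho^*\cE_i$ is flat. This gives a holomorphic connection on $\cE_i$ outside codimension two, which extends to $Y$ by Hartogs' theorem. By Theorem~\ref{thm:hol}, $r=0$.
\end{proof}

\section{An example outside class $\mathcal C$}\label{sec:ex}

We now prove Theorem~\ref{thmD}. Non-K\"ahler families of tori of the kind used here go back to Blanchard \cite{Bl}; see also \cite{So}. We arrange the base so that the canonical bundle is trivial, twist the family to make it simply connected, and then construct the rigid structure.

\subsection{A simply connected family of tori}

Let $S\subset\mathbb P^3$ be the Fermat sextic $x_1^6+\dots+x_4^6=0$. It is simply connected, and $K_S=\cO_S(2)$. The plane $x_1=\sqrt{-1}\,x_2$ cuts it in six lines. Each has self-intersection $-4$ and any two have intersection number $1$, so their classes are linearly independent. The N\'eron--Severi group is primitive in $H^2(S,\Z)$. Hence there are line bundles $L_1,\dots,L_6$ whose Chern classes are part of a basis of $H^2(S,\Z)$.

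Let $A=\Lambda^2(\C^4)^*$. The forms $a$ with $a(x,\cdot)=0$ define, as $[x]$ runs over $S$, a rank three subbundle $\mathcal K\subset A\otimes\cO_S$. The quotient is $\cV\simeq\Om^1_{\mathbb P^3}(2)|_S$, so $\det\cV\simeq K_S$. Consider the real form
\[
A_\R=\{a\in A:\ a_{34}=\overline{a_{12}},\ a_{42}=\overline{a_{13}},\ a_{23}=\overline{a_{14}}\}.
\]
The Pfaffian $a_{12}a_{34}+a_{13}a_{42}+a_{14}a_{23}$ is positive definite on $A_\R$ and vanishes on $\mathcal K$. So $A_\R$ maps isomorphically onto every fibre of $\cV$. Fix a lattice $\Lambda\subset A_\R$ with basis $a_1,\dots,a_6$, which identifies $A/\Lambda$ with $(\C^*)^6$.

Take the principal $A/\Lambda$-bundle on $S$ defined by $L_1,\dots,L_6$, and let $\pi:M\to S$ be its quotient by the fibrewise action of $\mathcal K$. Over a small open set $U\subset S$ we have $\pi^{-1}(U)\simeq\cV|_U/\Lambda$. These pieces are glued by translations by holomorphic sections of $\cV$. So $M$ is a compact complex fivefold with relative tangent bundle $\pi^*\cV$, and
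\[
K_M\simeq\pi^*(K_S\otimes\det\cV^{*})\simeq\cO_M .
\]
Each fibre of $\mathcal K$ is a real complement of $A_\R$. Hence $M$ is diffeomorphic to the fibre product of the unit circle bundles of the $L_j$. In its homotopy sequence, the map $\pi_2(S)=H_2(S,\Z)\to\Z^6$ is given by the classes $c_1(L_j)$, so it is onto. Thus $M$ is simply connected.

The pull-back of a nonzero section of $K_S$ is a two-form vanishing on a divisor. This proves Theorem~\ref{thmD}(1).

\subsection{A rigid structure}

Let $J\to M$ be the bundle of $2$-jets at $0$ of maps $\gamma:\C^2\to M$. Give the first derivatives $\gamma'$ weight one and the second derivatives $\gamma''$ weight two. Let $\mathcal P_d$ be the vector bundle on $M$ of polynomial functions of weight $d$ on the fibres of $J$. It is associated with $R^2(M)$ through a rational $D^2$-module. So any finite family of sections of $\mathcal P_d$ is a holomorphic geometric structure of affine type and order two.

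Use local coordinates $(b,v)$ on $M$, where $b=(b^1,b^2)$ are coordinates on $U\subset S$ and $v=(v^1,v^2,v^3)$ are linear coordinates on the fibres of $\cV|_U$. Write $\gamma=(b(t),v(t))$ and $\Delta=\det b'(0)$. Sending $db^1\wedge db^2$ to $\Delta$ defines a global injection $\pi^*K_S\to\mathcal P_2$.

The sheaf $\mathcal G=\pi_*\mathcal P_6$ is coherent and $K_S$ is ample, so $\mathcal G\otimes K_S^m$ is globally generated for some $m\ge1$. By multiplication, a basis of its sections gives sections $\Phi_1,\dots,\Phi_q$ of $\mathcal P_{6+2m}$. Set $\phi=(\Phi_1,\dots,\Phi_q)$.

\begin{lemm}\label{lem:top}
At every $\gamma\in J$ with $\Delta\ne0$, the differentials of $\Phi_1,\dots,\Phi_q$ with respect to $\gamma''$ have no common nonzero kernel vector.
\end{lemm}

\begin{proof}
If $\Psi$ is a local section of $\mathcal G$, then $\Delta^m\Psi$ is locally an $\cO_S$-linear combination of the $\Phi_j$. Neither $\Delta$ nor the functions on $S$ involve $\gamma''$. So it suffices to prove the statement for a family of local sections of $\mathcal G$.

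The $1$-jet map $A\otimes\cO_S\to J^1\cV$ is injective on every fibre. Indeed, if the section defined by $a\in A$ has zero $1$-jet at $[x]$, then the kernel of $a$ contains the three-dimensional tangent space of the cone over $S$ at $x$. A skew form on $\C^4$ with such a kernel is zero. After shrinking $U$, choose a holomorphic left inverse $(\ell_1,\dots,\ell_6)$ of this map, written in the basis $(a_k)$. For a local section $\sigma$ of $\cV$, put
\[
D^i_{\mu\nu}\sigma=\partial_\mu\partial_\nu\sigma^i-\sum_k\ell_k(j^1\sigma)\,\partial_\mu\partial_\nu a_k^i .
\]
These operators annihilate $A$, and in particular $\Lambda$. Consider the functions
\[
\Delta^2\,\frac{\partial^2b^\mu}{\partial t_\alpha\partial t_\beta}(0),\qquad\qquad
\Delta^3\,\big(D^i_{\mu\nu}(v\circ b^{-1})\big)(b(0)) .
\]
Writing $\sigma=v\circ b^{-1}$, the chain rule gives $\sigma'=v'b'^{-1}$ and $\sigma''=(v''-\sigma'b'')(b'^{-1}\cdot,b'^{-1}\cdot)$. So both kinds of functions are polynomials of weight six. They are invariant under $\Lambda$, so they are sections of $\mathcal G$ over $U$. A variation of $(b'',v'')$ which kills the differentials of the first kind leaves $b''$ fixed. If it also kills those of the second kind, it leaves $v''$ fixed.
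\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}(2)]
We first prove that $\phi$ is rigid. Centre the coordinates $(b,v)$ at a point $y\in M$, and let $l\ge2$. Suppose that $\psi=\mathrm{id}+C+\cdots$ preserves the $(l-1)$-jet of $\phi$ at $y$, where $C$ is homogeneous of degree $l+1$. We must show that $C=0$.

Let $e:\C^2\to\C^5$ be a linear map with $\Delta\ne0$, and put $\gamma_u(t)=e(u+t)$. At $t=0$, the values and first derivatives of $\psi\circ\gamma_u$ and $\gamma_u$ differ by $O(|u|^l)$. Their second derivatives differ by $(C\circ e)''(u)+O(|u|^l)$, and $(C\circ e)''$ is homogeneous of degree $l-1$. By assumption,
\[
\Phi_j(\psi\circ\gamma_u)-\Phi_j(\gamma_u)=O(|u|^l).
\]
Comparing terms of degree $l-1$, we see that the differential of each $\Phi_j$ with respect to $\gamma''$ at $\gamma_0$ kills $(C\circ e)''(u)$. Lemma~\ref{lem:top} gives $(C\circ e)''=0$, so $C\circ e=0$. The images of the maps $e$ fill a dense subset of $\C^5$, hence $C=0$.

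Finally, $K_S^3\subset\mathcal G$, so the span of the $\Phi_j$ contains the image of $H^0(S,K_S^{m+3})$. A local automorphism $\psi$ of $\phi$ therefore preserves the pull-backs to $M$ of all ratios of sections of $K_S^{m+3}$. These ratios embed $S$, so $\pi\circ\psi=\pi$. Thus every local vector field preserving $\phi$ is tangent to the fibres of $\pi$, and $\phi$ is nowhere locally homogeneous.
\end{proof}

\end{document}
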